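\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newcommand{\FF}{{\cal F}}
\newcommand{\HH}{{\cal H}}
\newcommand{\eps}{\varepsilon}
\newenvironment{proof}{\noindent{\bf Proof:}\,}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\,}

\title{The bipartite decomposition number of almost all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $bc(G)$ be the least number of complete bipartite graphs whose edge sets partition the edge set of $G$. Erd\H{o}s conjectured that the random graph $G=G(n,0.5)$ satisfies $bc(G)=n-\alpha(G)$ with high probability, where $\alpha(G)$ is the independence number. Alon disproved this, and Alon, Bohman and Huang showed that $bc(G)\le n-(1+c)\alpha(G)$ for a small constant $c>0$. The order of magnitude of $n-bc(G)$ remained open. We show that this quantity is concentrated on at most two explicit values: with high probability
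$$
n-bc(G)=\Big\lfloor \kappa\log_2 n-\frac{\kappa}{\kappa-1}\log_2\log_2 n+c_0+o(1)\Big\rfloor ,
$$
where $\kappa=1+\sqrt{1+1/\log_2(4/3)}\approx 2.8465$ and $c_0\approx-0.717$.
\end{abstract}

\section{Introduction}

A {\em biclique} of a graph $G$ is a complete bipartite subgraph, and $bc(G)$ is the least number of bicliques whose edge sets partition $E(G)$. The study of this parameter goes back to Graham and Pollak \cite{GP}, who showed that $K_n$ requires $n-1$ bicliques.

Every vertex cover yields a partition into stars, and so a graph with $n$ vertices and independence number $\alpha(G)$ satisfies $bc(G)\le n-\alpha(G)$. For $G=G(n,0.5)$ we have $\alpha(G)=(2+o(1))\log_2 n$ with probability tending to $1$ ({\em whp}), see \cite{BE}. Erd\H{o}s (see \cite{KRW}) conjectured that whp no partition of this graph does better than the stars.

Alon \cite{Al} refuted the conjecture by saving one biclique for most values of $n$. Alon, Bohman and Huang \cite{ABH} then proved that whp $bc(G)\le n-2.015\log_2 n$, and asked whether $n-bc(G)=O(\alpha(G))$ whp. In the other direction, Chung and Peng \cite{CP} showed that whp $bc(G)\ge n-(\log n)^{3+\eps}$ for every fixed $\eps>0$.

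More is known for $G(n,p)$ with a fixed $p<0.5$. Bohman and Hofstad \cite{BH}, extending results of \cite{Al}, proved that $bc=n-\alpha$ whp if $p<p_0\approx0.312$, and that $bc=n-(1+\Theta(1))\alpha$ whp if $p_0<p<0.5$. They left open whether $n-bc=\Theta(\log n)$ for $p=0.5$.

Here we determine the typical value of $bc(G(n,0.5))$. All logarithms are in base $2$. Put
$$
\beta=\log\frac43,\qquad \kappa=1+\sqrt{1+1/\beta}=2.84646\ldots,\qquad
x_0=\kappa(3-\kappa),\qquad z_0=\kappa(\kappa-2)=\frac1\beta ,
$$
$$
c_0=\frac1{\kappa-1}\left[x_0\Big(\log\frac e{x_0}+\frac12\Big)+z_0\Big(\log\frac e{z_0}+\frac{\beta-3}2\Big)\right]\approx-0.717 ,
$$
and
$$
k^*=k^*(n)=\kappa\log n-\frac{\kappa}{\kappa-1}\log\log n+c_0 .
$$

\begin{theo}
\label{t11}
For every fixed $\eps>0$, the random graph $G=G(n,0.5)$ satisfies whp
$$
\lfloor k^*-\eps\rfloor\le n-bc(G)\le\lfloor k^*+\eps\rfloor .
$$
\end{theo}

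In particular $bc(G)=n-(\kappa/2+o(1))\alpha(G)$ whp. This answers the questions of \cite{ABH} and \cite{BH} mentioned above, and shows that the constant $c$ in the bound $bc(G)\le n-(1+c)\alpha(G)$ can be any number below $\kappa/2-1=0.4232\ldots$, and no number above it.

As in \cite{CP,Al,BH}, we look for an induced subgraph that has many more vertices than it needs bicliques. The importance of bicliques with a side of size two was recognized in \cite{BH}, and our construction consists of such bicliques. We find it by the second moment method, handling large overlaps by the idea of \cite{ABH} that a typical copy reveals its own structure. Most of the work goes into showing that no other subgraph does better. For this we prove an upper bound on the number of graphs that can be partitioned into bicliques when one side of each biclique is prescribed.

Section 2 contains the construction and Section 3 the counting bound. The proof of Theorem \ref{t11} is completed in Section 4, and Section 5 lists some remaining questions. We write $L=\log n$, $\ell=\log L$ and $\gamma=1/\kappa$, and take $n$ to be large throughout.

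\section{Pairs of vertices and the second moment}

A {\em frame} consists of $x$ vertices, called {\em singles}, and $z$ {\em pairs} of vertices, all disjoint. Put $k=x+z$ and $m=x+2z$. The frame is {\em good} in $G$ if the following hold.
\begin{itemize}
\item There is no edge between two singles or inside a pair.
\item Each single is adjacent to both or to neither of the vertices of each pair.
\item The edges between any two pairs form one of six patterns: no edge, all four edges, or two edges with a common end.
\end{itemize}
The graph induced on a good frame splits into at most $z$ bicliques, each having one of the pairs as a side. Adding stars centered at the other $n-m$ vertices gives $bc(G)\le n-k$.

For any $m$ and $k$ define
$$
\Delta(m,k)=m-(\kappa-1)k,\qquad
\sigma(m,k)=\gamma mk-\frac{2k-m}{2}+\frac{(1-\beta)(m-k)}2 .
$$
Since $\beta\kappa(\kappa-2)=1$, we have $k^2+\beta z^2=2\gamma mk+\beta\Delta^2$. Thus a given frame is good with probability
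$$
p=2^{-{x\choose2}-xz-z}(3/8)^{z\choose2}=2^{-\sigma-\beta\Delta^2/2}.
$$
If $k=k^*+\tau$, then
\begin{equation}
\label{e21}
m(L-\gamma k)-k\ell=\frac{\Delta\ell}{\kappa-1}-\gamma(c_0+\tau)m .
\end{equation}
Suppose that $\tau=O(1)$ and $|\Delta|\le L^{2/3}$. Then $x=2k-m=(x_0+o(1))L$, $z=m-k=(z_0+o(1))L$ and $\gamma m=(\kappa-1+o(1))L$. Stirling's formula, (\ref{e21}) and the definition of $c_0$ give
\begin{equation}
\label{e22}
\log\frac{n^m}{x!\,z!\,2^z}-\sigma(m,k)=-(\kappa-1)\tau L+o(L).
\end{equation}

\begin{prop}
\label{p21}
For every fixed $\eps>0$, whp $n-bc(G)\ge\lfloor k^*-\eps\rfloor$.
\end{prop}

\begin{proof}
Take $k=\lfloor k^*-\eps\rfloor$, $z=\lfloor(\kappa-2)k\rfloor$ and $x=k-z$. Then $\Delta=O(1)$, and by (\ref{e22}) the expected number $\mu$ of good frames tends to infinity. Note that $x\le x_0L$ and $z\le z_0L$. Call a good frame {\em typical} if
\begin{itemize}
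\item[(a)] whenever $u$ is a paired vertex and $v$ is another vertex of the frame, not the partner of $u$, at least $x/3$ singles are adjacent to exactly one of $u,v$, and
\item[(b)] every independent set contains fewer than $x/20$ paired vertices.
\end{itemize}
Given that a frame is good, (a) fails with probability at most $m^2e^{-\Omega(x)}$. Under the same conditioning, vertices taken from distinct pairs span a uniformly random graph, so (b) fails with probability at most $2^{m-\Omega(x^2)}$. Hence the number $X$ of typical good frames has $E(X)=(1-o(1))\mu$. By Chebyshev's Inequality it suffices to show that $E(X^2)\le(1+o(1))\mu^2$.

Let $\FF$ be a frame with vertex set $U$, and let $S\subseteq U$. Let $f_S$ be the density, relative to the uniform distribution, of the law of $G[S]$ given that $\FF$ is good. Put $q(S)=\log E(f_S^2)$. If $S$ consists of $a$ singles, $y$ whole pairs and $g$ halves of pairs, then
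\begin{equation}
\label{e23}
q(S)={a\choose2}+ay+y+(1+\beta){y\choose2}+\nu yg,\qquad \nu=\log\frac{10}9 .
\end{equation}
Indeed, $f_S$ is a product of independent factors. The edge between a half and a single or another half is uniform, and the two edges between a half and a whole pair have the distribution $(\frac13,\frac13,\frac16,\frac16)$. In particular $2^{q(U)}=1/p$.

If a second frame $\FF'$ meets $U$ exactly in $S$, then, in the obvious notation, both are good with probability
$$
p^2E(f_Sf'_S)\le \tfrac12p^2\big(2^{q(S)}+2^{q'(S)}\big).
$$
Our sums are symmetric in $\FF$ and $\FF'$, so we may use $p^22^{q(S)}$ as the bound. The choices with $|S|\le1$ contribute at most $\mu^2$ to $E(X^2)$. We split the others into two cases.

\step{Case 1:} $2\le|S|\le m-x/20$. Consider
$$
\psi(a,y,g)=a+2y+g-\tfrac12(a+y)^2-\tfrac\beta2y^2-\nu yg
$$
for $0\le a\le x_0$, $y,g\ge0$ and $y+g\le z_0$. As $\nu z_0<0.37$, we have $\psi(a,y,g)\ge\psi(a,y,0)+g/2$. The function $\psi(a,y,0)$ is strictly concave, vanishes at $(0,0)$ and $(x_0,z_0)$, and is positive at $(x_0,0)$ and $(0,z_0)$. So $\psi$ is positive except at the origin and at $(x_0,z_0,0)$. Moreover, $\psi/(a+2y+g)$ tends to $1$ at the origin. By compactness and (\ref{e23}), there is a constant $\eta>0$ with $q(S)\le(1-\eta)|S|L$ throughout Case 1. At most a fraction $(m/n)^{|S|}$ of all frames contain $S$, so this case contributes at most
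$$
\mu^2\sum_{i\ge2}m^i(m/n)^in^{(1-\eta)i}=o(\mu^2).
$$

\step{Case 2:} $|S|=m-j$ with $0\le j<x/20$. Suppose both frames are good and typical, and let $I,I'$ be their sets of singles. By (b), $|I\cap I'|\ge0.9x$. By (a), with $v$ a single, each paired vertex of $\FF$ has a neighbor in $I\cap I'$ and is therefore not in $I'$. By symmetry the frames have the same singles in $S$. The two vertices of a pair of $\FF'$ have the same neighbors in $I\cap I'$, so (a) and symmetry show that the frames also have the same pairs inside $S$. Hence $\FF'$ is determined by $\FF$, by $S$, and by its $j$ new vertices and their partners, if any. This leaves at most $(nm^2)^j$ choices.

If $S$ misses $a$ singles, $y$ whole pairs and $g$ halves of pairs, then $j=a+2y+g$, and (\ref{e23}) gives
\begin{align*}
q(U)-q(S)&\ge(a+y+g)(k-j)+\beta(y+g)(z-j)-\nu zg-O(j)\\
&\ge(2.8a+3.7y+3.4g)L-O(j)\ge1.5jL .
\end{align*}
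Thus this case contributes at most $\mu\sum_{j\ge0}(m^2n^{-0.5})^j=O(\mu)=o(\mu^2)$.
\end{proof}

\section{Counting graphs with prescribed bases}

Let $U$ be a set of $m$ vertices. A family $\HH$ of distinct subsets of $U$ is {\em sparse} if any $j\ge1$ of its members cover at least $j+1$ vertices. Equivalently, each nonempty $S\subseteq U$ contains at most $|S|-1$ members. A member of size two is {\em lone} if it meets no other member of size two. The {\em defect} of $\HH$ is the number of its members that are not lone pairs.

An {\em $\HH$-graph} is an edge disjoint union of bicliques $A\times B_A$, one for each $A\in\HH$, where $B_A\subseteq U\setminus A$ may be empty. We call $A$ the {\em base} of this biclique. The ${m\choose2}$ potential edges are called {\em cells}. If the cells have weights $\omega$, then $\omega(O)$ denotes the product of the weights of the cells in $O$.

\begin{prop}
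\label{p31}
There is an absolute constant $c>0$ such that the following holds for all large $m$. Let $\HH$ be a sparse family of $m-k$ subsets of $U$, with defect $d$. Then there are a set $I\subseteq U$ with $|I|\le2k-m+2d$ and weights $0<\omega\le1$ on the cells such that
\begin{itemize}
\item[(i)] each vertex outside $I$ lies in at most one cell of weight exceeding $3/4$, and
\item[(ii)] for every set $O$ of cells, the number of $\HH$-graphs with no edge in $O$ is at most
$$
\omega(O)\,2^{{m\choose2}-\sigma(m,k)-c\Delta(m,k)^2-cdm}.
$$
\end{itemize}
\end{prop}

Up to the coefficient of $\Delta^2$, the bound for $d=0$ is the count of Section 2. Each unit of defect costs a further factor exponential in $m$. We use the constants
$$
\phi=\frac{1+\sqrt5}2,\qquad\theta=\frac1{\sqrt3},\qquad\lambda=0.64,\qquad\xi=1.987 .
$$
We begin with two lemmas. The first adapts the argument by which Lov\'asz \cite{Lo} shrinks the members of a sparse family to the edges of a forest.

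\begin{lemma}
\label{l32}
In a sparse family, the members of size at least four can be replaced by subsets of size three so that the family remains sparse, and in particular its members remain distinct.
\end{lemma}

\begin{proof}
Let $A$ be a member with $|A|\ge4$. It suffices to remove one vertex from $A$. Call a nonempty set $S$ {\em tight} if it contains $|S|-1$ members other than $A$. No tight set contains $A$. The union of two intersecting tight sets is tight, since the number of members contained in a set is supermodular. Hence $A-v$ lies in a tight set for at most one $v\in A$. For every other $v$, replacing $A$ by $A-v$ preserves the covering condition. These $|A|-1$ or more sets $A-v$ cannot all be members already, for then $A$ would contain $|A|$ members, counting itself.
\end{proof}

For a forest $F$ let $\Xi(F)=\sum\theta^{|Y|}$, where the sum is over all choices of a matching $M$ and an independent set $Y$ disjoint from $V(M)$.

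\begin{lemma}
\label{l33}
(i) A forest with $t\ge1$ vertices has at most $2\phi^{t-2}$ matchings.

\noindent
(ii) Let $T$ be a tree with $t$ vertices and let $O$ be a proper subset of $\{1,2\}\times V(T)$. There are at most $2\cdot3^{t-1}\theta^{|O|}$ ways to choose edge disjoint matchings $M_1,M_2$ of $T$ and a set $Y\subseteq V(T)$ so that $\{1\}\times V(M_1)$, $\{2\}\times V(M_2)$, $\{1,2\}\times Y$ and $O$ are pairwise disjoint.

\noindent
(iii) If $T$ is a tree with $t\ge2$ vertices and $O\subseteq V(T)$, then $\Xi(T-O)\le3.155\,\xi^{t-2}\theta^{|O|}$.
\end{lemma}

\begin{proof}
(i) This is clear if $t\le2$ or there are no edges. Otherwise use induction, distinguishing whether a given leaf is matched, and the identity $\phi^2=\phi+1$.

(ii) Delete each vertex both of whose copies are in $O$. Since $3\theta^2=1$ and $2\cdot 3^{t-1}=\frac23\cdot3^t$, it suffices to treat the remaining components separately. So let $R$ be the set of vertices with a copy in $O$, and assume $|R|=|O|$.

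The union $J=M_1\cup M_2$ consists of disjoint paths, and vertices of $R$ have degree at most $1$ in it. Suppose it has $r$ paths, so that $|V(J)|=|J|+r$. Each path can be split between $M_1$ and $M_2$ in two ways, and in at most one if it meets $R$. At least $|R\cap V(J)|/2$ of the paths meet $R$. Finally $Y$ avoids $V(J)\cup R$. Thus a given $J$ arises from at most $2^{t-|J|}\prod_{v\in R}\chi_v$ choices, where $\chi_v$ equals $1/2$, $1/\sqrt2$ or $0$ according as the degree of $v$ in $J$ is $0$, $1$ or larger.

The total is therefore at most $2^t(3/2)^{t-1}E\prod_{v\in R}\chi_v$, where $J$ now contains each edge independently with probability $1/3$. If $v$ has degree $j$ in $T$, then
$$
E(\chi_v^2)=\tfrac14(1+j)(2/3)^j\le\tfrac13 .
$$
The variables $\chi_v$ in either color class of $T$ are independent. The Cauchy--Schwarz inequality, applied to the two classes, gives $E\prod_{v\in R}\chi_v\le\theta^{|R|}$.

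(iii) We first prove that $\Xi(T)\le3.155\,\xi^{t-2}$ for every tree with $t\ge1$ vertices. For $t=1,2$ the values are $1+\theta$ and $2+2\theta$. If $t\ge3$, some vertex $u$ is adjacent to $j\ge1$ leaves and to exactly one further vertex $w$. Delete $u$ and these $j$ leaves to get $T'$. Write $\Xi(T')=\Xi_0+\Xi_Y+\Xi_M$, according as $w$ is unused, in $Y$, or matched.

If $w$ is unused, we can either add it to $Y$, or remove one of its neighbors from $Y$ and match $w$ to that neighbor. Both operations are injective, so $\theta\Xi_0\le\Xi_Y+\theta^2\Xi_M$. Put $K=\theta+(1+\theta)^j$. Considering the status of $u$,
$$
\Xi(T)=(1+\theta)^{j-1}(1+\theta+j)\,\Xi(T')+K\Xi_0+\theta\Xi_M .
$$
As $K>2$, we have
$$
(1+\theta)(K\Xi_0+\theta\Xi_M)\le K\Xi_0+K\Xi_Y+(K\theta^2+\theta+\theta^2)\Xi_M\le K\,\Xi(T').
$$
Hence $\Xi(T)\le f_j\,\Xi(T')$, where $f_j=(1+\theta)^{j-1}(2+\theta+j)+\theta/(1+\theta)$. Now $f_1<3.944<\xi^2$, $f_2<7.6<\xi^3$, and $f_{j+1}<1.93f_j$ for $j\ge2$. So $f_j\le\xi^{j+1}$, which completes the induction.

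If $T-O$ is nonempty, multiply the bounds for its components and use $3.155<\xi^2$ and $1/\xi<\theta$. If it is empty, use $3.155\,\theta^2>1$ and $\xi\theta>1$.
\end{proof}

The rest of this section is the proof of Proposition \ref{p31}.

\step{Tiles.}
For $A\in\HH$ and $w\notin A$, the {\em tile} $(A,w)$ covers the cells $aw$, $a\in A$. An $\HH$-graph is specified by a set of pairwise disjoint tiles. Shrink the large members of $\HH$ by Lemma \ref{l32}. Disjoint tiles remain disjoint and still specify the original graph. From now on $\HH$ consists of pairs and triples, and we count sets of disjoint tiles that avoid $O$. Since the pairs were not changed, we may identify two such sets if they have the same tiles based on triples and their tiles based on pairs cover the same cells.

\step{Pieces.}
The pairs form a forest. Its components with at least two vertices are the {\em tree pieces}. A connected component of the hypergraph $\HH$ that contains no pair has fewer triples than vertices, so it has a vertex of degree at most two. Choose one such vertex in each of these components, isolated vertices included, and let $I$ be the set of chosen vertices.

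Start with $I$ and the tree pieces, and add the triples one at a time, each meeting the set of vertices already present. Take the triples that meet $I$ first. If a triple brings two new vertices, they form a {\em $2$-piece}. If it brings one, that vertex is a {\em $1$-piece}. If it brings none, the triple is {\em spare}. The pieces partition $U\setminus I$. A tree piece {\em owns} its edges, and any other piece owns the triple that created it. Each triple has at most one vertex in $I$. A spare triple has none, because a vertex of $I$ lies in at most two triples, and these are distinct and are the first in their component.

{\em Mark} two leaves of each tree piece and both vertices of each $2$-piece. The other vertices outside $I$ are {\em unmarked}. For a piece $P$, let $2z_P\in\{0,2\}$ and $s_P$ be its numbers of marked and unmarked vertices. Put $x=|I|$, $z=\sum z_P$ and $s=\sum s_P$. Let $h$ be the number of spare triples and $z_2$ the number of $2$-pieces. Then
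\begin{equation}
\label{e31}
m=x+2z+s,\qquad k=x+z-h,\qquad h\le z,\qquad s+h+z_2\le d\le2(s+h+z_2).
\end{equation}
Here $h\le z$ holds because each component of $\HH$ has more vertices than members and at most one vertex in $I$. In particular $|I|=2k-m+s+2h\le2k-m+2d$.

The weight of a cell depends on its two ends as follows.
$$
\begin{array}{c|ccc}
 & I & \mbox{marked} & \mbox{unmarked}\\ \hline
I & 1 & 1/\sqrt2 & 1/\phi\\
\mbox{marked} & 1/\sqrt2 & \lambda & \theta\\
\mbox{unmarked} & 1/\phi & \theta & \theta
\end{array}
$$
There is one exception. A cell that is a member of $\HH$ and meets no other member gets weight $1$. No tile covers such a cell. Assertion (i) of the proposition holds, and all weights are at least $\theta$.

\step{Blocks.}
For pieces $P,Q$, possibly equal, the block $PQ$ consists of the cells with one end in $P$ and the other in $Q$. For $u\in I$, the block $u$ consists of the cells joining $u$ to $U\setminus I$. If $P$ owns $A$, assign the tile $(A,w)$ to the block $PQ$ when $w\in Q$, and to the block $w$ when $w\in I$. The tiles based on spare triples are assigned to an extra block that has no cells.

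Number the pieces $P_1,P_2,\ldots$ in order of appearance, trees first. Order the blocks by placing the extra block first, then the blocks $P_iP_j$ by decreasing $i+j$, and then the blocks $u\in I$. No tile covers a cell of a block earlier than its own.

The {\em outer weight} of a set of tiles of a block $\Gamma$ is the weight of the set of cells that they cover outside $\Gamma$. Call $Z$ a {\em bound} for $\Gamma$ if, for every $O\subseteq\Gamma$, the outer weights of all sets of disjoint tiles of $\Gamma$ that avoid $O$ sum to at most $Z\omega(O)$. When $\Gamma$ joins two tree pieces, possibly equal, its tiles lie inside it, and sets of tiles that cover the same cells are counted once.

The product of bounds for two consecutive blocks is a bound for their union. To see this, fix the tiles of the first block, add the cells they cover in the second to $O$, apply the second bound, and then sum using the first. The only cells in no block lie inside $I$ and have weight $1$. So the number $N$ of $\HH$-graphs with no edge in $O$ is at most $\omega(O)$ times the product of bounds for all the blocks.

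For the extra block, summing over all sets of tiles gives the bound $2^{h(b_1x+2b_2z+b_3s)}$, where
$$
b_1=\log(1+2^{-3/2}),\qquad b_2=\log(1+\lambda^3),\qquad b_3=\log(1+\theta^3).
$$

\begin{claim}
\label{c34}
The other blocks have the following bounds.
\begin{itemize}
\item[(i)] For distinct pieces $P,Q$, the block $PQ$ has the bound
$$
6^{z_Pz_Q}\,3.11^{z_Ps_Q+s_Pz_Q}\,\xi^{s_Ps_Q}.
$$
If one of $P,Q$ is a $2$-piece, $6$ can be replaced by $5.97$.
\item[(ii)] The blocks $PP$ have bounds whose product is at most $2^{O(d)}\prod_P\xi^{s_P^2/2}$.
\item[(iii)] Each block $u\in I$ has the bound $2^z\phi^s$.
\end{itemize}
\end{claim}

\noindent{\bf Proof of Claim:}\,
(i) Fix $O\subseteq PQ$. When $P$ is a tree, we subdivide the block. The {\em row} of $v\in P$ is the set of cells joining $v$ to $Q$. Call $O$ {\em exceptional} if it contains the rows of both marked leaves of $P$. Root $P$ at a marked leaf $\rho$, whose row is not contained in $O$ unless $O$ is exceptional. Let $\rho'$ be the neighbor of $\rho$.

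The rows of $\rho$ and $\rho'$ form the {\em top}. Each of the other $s_P$ rows is a sub-block by itself, and the parent of its vertex is unmarked. Order the sub-blocks so that children precede parents. A tile whose base is owned by $Q$ belongs to its row, and a tile based on an edge of $P$ belongs to the row of the end farther from the root. We multiply bounds for the sub-blocks as above. Earlier sub-blocks never cover a cell in the row of a marked leaf. Hence, unless $O$ is exceptional, the top is never entirely forbidden.

\step{Case 1:} $P$ and $Q$ are trees, say with $s_P\le s_Q$. Give cost $0$ to the tiles based on $\rho\rho'$, cost $1$ to those based on edges of $Q$, and cost $2$ to the rest. For each set of cells that can be tiled, fix a cheapest tiling. For edges $e$ of $P$ and $e'$ of $Q$, the two tiles $(e,w)$, $w\in e'$, cover the same cells as the two tiles $(e',v)$, $v\in e$. So in a cheapest tiling no edge of $Q$ is used in both rows of the top. Also, for each edge $e\neq\rho\rho'$ of $P$, the vertices $w$ for which $(e,w)$ is used form an independent set in $Q$.

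Within this block use the weight $\theta$ for every cell. By Lemma \ref{l33}(iii), each row outside the top has the bound $3.155\,\xi^{s_Q}$. By Lemma \ref{l33}(ii), the top contributes a factor of $6\cdot3^{s_Q}$ if $O$ is not exceptional. If $O$ is exceptional, $1.5$ times this factor suffices, since it also covers an entirely forbidden top. But then $O$ contains four cells of weight $\lambda$, and $(\lambda/\theta)^4>1.5$, so $1.5\,\theta^{|O|}\le\omega(O)$. In either case the count is at most
$$
6\cdot3^{s_Q}\,(3.155\,\xi^{s_Q})^{s_P}\,\omega(O)\le6\cdot3.11^{s_P+s_Q}\,\xi^{s_Ps_Q}\,\omega(O),
$$
since $s_P\le s_Q$ and $3\cdot3.155<3.11^2$.

\step{Case 2:} $Q$ is a $2$-piece, and $P$ is a tree or a $2$-piece. Suppose first that $P$ is a tree. The tile in row $v$ based on the triple of $Q$ has outer weight at most $a_v$, where $a_v=1/\sqrt2$ if $v$ is marked and $a_v=1/\phi$ otherwise. According as $0$, $1$ or $2$ of its cells are forbidden, a row outside the top requires a factor of at most
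$$
(1+\theta)^2+a_v,\qquad(1+\theta)/\theta,\qquad\theta^{-2}.
$$
It thus has the bound $3.11$ if $v$ is unmarked, and $3.2$ if $v$ is marked.

For the top, the sum of outer weights is at most $3+(1+a_\rho)(1+a_{\rho'})$ if no cell is forbidden. It is at most $2+1/\sqrt2$ if one cell is forbidden, $1+1/\sqrt2$ if a row is forbidden, and $2$ if the two cells at a vertex of $Q$ are forbidden. In all other cases it is $1$.

If $s_P=0$, all four cells have weight $\lambda$. The largest resulting ratio is $\lambda^{-4}<5.97$. The same bound holds if $P$ is a $2$-piece, as its tiles have outer weight at most $1$.

If $s_P\ge1$, the cells in row $\rho$ have weight $\lambda$ and those in row $\rho'$ have weight $\theta$. The ratios are then below $5.77$, except for the ratio $(\theta\lambda)^{-2}$ of an entirely forbidden top. So if $O$ is not exceptional, the top and the other marked row together contribute at most $5.77\cdot3.2$. If $O$ is exceptional, they contribute at most $(\theta\lambda)^{-2}\lambda^{-2}<18$. Both numbers are less than $5.97\cdot3.11$, and the bound $5.97\cdot3.11^{s_P}$ follows.

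\step{Case 3:} $Q$ is a $1$-piece. All cells of the block have weight $\theta$. The triple of $Q$ has at most one vertex in $I$. So its tile at $v\in P$ has outer weight at most $a_v$, where now $a_v=\lambda/\sqrt2<0.45255$ if $v$ is marked and $a_v=\theta/\phi<0.357$ otherwise.

Let $P$ be a tree. A row outside the top has the bound $\max(1+\theta+a_v,1/\theta)$. This is less than $\xi$ if $v$ is unmarked, and less than $2.03$ if $v$ is marked. The top has the bound
$$
\max\big(1+(1+a_\rho)(1+a_{\rho'}),\ (1+a_\rho)/\theta,\ \theta^{-2}\big),
$$
which is less than $3.11$ if $s_P=0$ and equals $3$ if $s_P\ge1$. As $3\cdot2.03<3.11\,\xi$, the block has the bound $3.11\,\xi^{s_P}$. The estimate for $s_P=0$ again applies when $P$ is a $2$-piece. If $P$ is a $1$-piece, the block has the bound $\max(1+2\theta/\phi,1/\theta)<\xi$. This proves (i).

\medskip
(ii) If $|P|\le2$, no tile is assigned to $PP$. The bound is $1$, except that it is $1/\lambda$ for the $O(d)$ pieces of size two that meet a triple.

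Let $P$ be a tree with $t=s_P+2\ge3$ vertices. Order them as $v_1,\ldots,v_t$ so that each initial segment $v_1,\ldots,v_j$ spans a subtree $T_j$. For $j\ge2$ let $e_j$ be the edge joining $v_j$ to $T_{j-1}$, and give cost $j$ to the tiles based on $e_j$. Let row $j$ consist of the cells joining $v_j$ to $T_{j-1}$. Assign each tile to the row of the last of its three vertices, and order the rows by decreasing $j$.

In a cheapest tiling, the vertices $w\in T_{j-1}$ for which $(e_j,w)$ is used form an independent set, by the exchange of Case 1. Use the weight $\theta$ for all cells. Row $2$ has the bound $1/\theta$, and by Lemma \ref{l33}(iii) row $j\ge3$ has the bound $3.155\,\xi^{j-3}$. The product is at most $2^{O(s_P)}\xi^{s_P^2/2}$, and $\sum s_P\le d$.

\medskip
(iii) Form a forest $F$ on $U\setminus I$ as follows. Take the edges of the tree pieces, join the two vertices of each $2$-piece, and join each $1$-piece to another vertex of its triple that lies outside $I$. The edges of $F$ correspond to the members of $\HH$ that are not spare. Thus disjoint tiles of the block $u$ correspond to a matching of $F$. The forest has $z$ components, each with exactly two marked vertices.

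Consider a component with $t$ vertices, $j$ of which are joined to $u$ by forbidden cells. If $j<t$, Lemma \ref{l33}(i) leaves at most $2\phi^{t-2}\phi^{-j}$ matchings, and each forbidden cell has weight at least $1/\phi$. If $j=t$, there is one matching, and the forbidden cells have weight exactly $1/(2\phi^{t-2})$. Multiplying over the components gives $2^z\phi^s$.
\hfill$\Box$

\step{The product of the bounds.}
Since $\log(6/5.97)>0.007$, the claim gives
\begin{align*}
\log\frac N{\omega(O)}\le{}&{z\choose2}\log6+zs\log3.11+\frac{s^2}2\log\xi+x(z+s\log\phi)\\
&+h(b_1x+2b_2z+b_3s)-0.003z_2z+O(d).
\end{align*}
By (\ref{e31}) and the identity $\log6=3-\beta$, the right hand side equals
$$
{m\choose2}-\sigma(m,k)-\frac R2+O(d),
$$
where $R$ is $0.006z_2z$ plus the quadratic form in $(x,z,s,h)$ with the symmetric matrix
$$
\begin{pmatrix}
1-2\gamma&1-3\gamma&1-\log\phi-\gamma&\gamma-b_1\\
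&1+\beta-4\gamma&2-\log3.11-\gamma&2(\gamma-b_2)\\
&&1-\log\xi&\gamma-b_3\\
&&&0
\end{pmatrix}.
$$
With an error of less than $10^{-5}$ in each entry, this matrix is
$$
\begin{pmatrix}
0.29737&-0.05394&-0.04556&-0.08544\\
&0.00978&0.01177&0.03087\\
&&0.00941&0.09738\\
&&&0
\end{pmatrix}.
$$
Its upper left $2\times2$ minor is exactly $0$, because $\beta\kappa(\kappa-2)=1$. Completing the square in $x$ therefore removes the $z^2$ term. With
$$
y=x-\frac{3-\kappa}{\kappa-2}\,z-(0.1531\ldots)s-(0.2873\ldots)h
$$
we get
$$
R\ge0.29y^2+0.006zs+0.002s^2+0.03hz+0.16hs-0.025h^2+0.006z_2z .
$$
Since $h\le z$ and $z_2\le z$, it follows from (\ref{e31}) that $R=\Omega\big(y^2+d(z+s)\big)$. On the other hand, (\ref{e31}) gives
$$
\Delta(m,k)=-(\kappa-2)y+O(d),\qquad d=O(z+s),\qquad m=O(|y|+z+s).
$$
Hence $R=\Omega(\Delta^2+dm)$. For large $m$ this absorbs the error $O(d)$, and Proposition \ref{p31} follows.
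\hfill$\Box$

\section{The proof of the main result}

By Proposition \ref{p21}, it remains to show that for $k=\lfloor k^*+\eps\rfloor+1$ the event $bc(G)\le n-k$ has probability $o(1)$. Write $k=k^*+\tau$, so that $\eps<\tau\le1+\eps$.

Suppose the event occurs. Let $U$ be a minimal set with $bc(G[U])\le|U|-k$, and put $m=|U|\ge k$. Then $bc(G[U])=m-k$, as otherwise any vertex could be deleted. Fix an optimal partition of $G[U]$, and take a smaller side of each biclique as its base. The bases are distinct, since two bicliques with the same base could be merged. They form a sparse family: if $j\ge1$ of them covered at most $j$ vertices, deleting these vertices would eliminate $j$ bicliques and contradict the minimality of $U$.

Let $c$ be as in Proposition \ref{p31}. Fix $\delta>0$ so that, for large $m$, a set of size $m$ has at most $2^{cm/2}$ subsets of size at most $\delta m$. Call a biclique {\em large} if both its sides have more than $\delta m$ vertices. The number $b$ of large bicliques in the partition is at most $\delta^{-2}$. The other bases form a sparse family $\HH$ with $m-k'$ members, where $k'=k+b$. Let $d$ be its defect and put $\Delta=\Delta(m,k')$. We bound the probability $P(m,b,d)$ that $G$ contains such a configuration with the given parameters.

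The family $\HH$ has $z'=m-k'-d$ lone pairs, which leave $x'=m-2z'$ other vertices. There are at most $n^m/(x'!\,z'!\,2^{z'})$ ways to choose $U$ and these pairs, and at most $2^{cdm/2}$ ways to choose the other members. Let $I$ and $\omega$ be given by Proposition \ref{p31}.

If a large biclique has $j$ vertices outside $I$, its edge set has weight at most $(3/4)^{j(\delta m-1)/2}$, by part (i) of the proposition. So the weights of all possible large bicliques on $U$ sum to at most
$$
3^{|I|}\big(1+2(3/4)^{(\delta m-1)/2}\big)^m\le2\cdot3^{|I|}.
$$
Apply part (ii), with $O$ the disjoint union of the edge sets of the $b$ large bicliques, and sum over their choices. This gives
\begin{equation}
\label{e41}
P(m,b,d)\le\frac{n^m}{x'!\,z'!\,2^{z'}}\;2^{-\sigma(m,k')-c\Delta^2-cdm/2}\,\big(2\cdot3^{\min(m,\,2k'-m+2d)}\big)^b .
\end{equation}
Let $d_0$ be a sufficiently large constant. We distinguish two cases.

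\step{Case 1:} $|\Delta|>L^{2/3}$ or $d>d_0$. Since $j!\ge m^je^{-m}$ for all $j$, and $x'+z'\ge k$ and $m\ge L$, we have $x'!\,z'!\ge L^ke^{-2m}$. Also $\sigma(m,k')=\gamma mk+O(m)$. By (\ref{e41}) and (\ref{e21}),
$$
\log P(m,b,d)\le\frac{\Delta\ell}{\kappa-1}-c\Delta^2-\frac{cdm}2+O(m),
$$
where the implied constant does not depend on $d_0$. Note that $m=O(L+|\Delta|)$. If $|\Delta|>L^{2/3}$, the right hand side is at most $-c\Delta^2/2\le-3L$. If $d>d_0$, the first two terms together are at most $O(\ell^2)$, and the right hand side is again at most $-3L$. There are $O(n^2)$ triples $(m,b,d)$, so this case contributes $o(1)$.

\step{Case 2:} $|\Delta|\le L^{2/3}$ and $d\le d_0$. There are $O(L)$ such triples. Here $x'$ and $z'$ differ by $O(1)$ from $2k'-m$ and $m-k'$, which changes their factorials by a factor of $2^{O(\ell)}$. Moreover $2k'-m=(x_0+o(1))L$. By (\ref{e41}) and (\ref{e22}), the latter applied with $k'$ in place of $k$,
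$$
\log P(m,b,d)\le-(\kappa-1)(\tau+b)L+b\,x_0L\log3+o(L).
$$
As $x_0\log3<0.7<\kappa-1$ and $\tau>\eps$, we get $P(m,b,d)\le n^{-\eps}$. So this case also contributes $o(1)$, and Theorem \ref{t11} is proved.
\hfill$\Box$

\section{Concluding remarks and open problems}

\begin{itemize}
\item If $k^*(n)$ stays bounded away from the integers, Theorem \ref{t11} gives the single value $bc(G)=n-\lfloor k^*\rfloor$ whp. We have not determined how the probability is shared between the two possible values when $k^*$ is within $o(1)$ of an integer.

\item The constant $\kappa$ has a simple origin. To first order, a good frame with $zL$ pairs and $(k-z)L$ singles exists when $k+z\ge(k^2+\beta z^2)/2$, and the best choice is $z=1/\beta$. The logarithm of $4/3$ enters because $6$ of the $16$ bipartite graphs between two pairs are allowed. Such a frame is far from bipartite, unlike the induced subgraphs used in \cite{Al} and \cite{ABH}.

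\item Our estimates are specific to $p=0.5$, where all graphs on a given vertex set are equally likely. For fixed $p_0<p<0.5$, the results of \cite{BH} determine $n-bc(G(n,p))$ only up to a constant factor. Are good frames asymptotically optimal throughout this range? For $p$ close to $1$ we expect bases of size greater than two to be useful, and it would be interesting to find the optimal structures there as well.
\end{itemize}

\end{document}
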